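# Solving Markov Decision Processes in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the cost of computing an ε-optimal policy of a finite Markov decision process (MDP) with known transitions. Value-iteration methods take time polynomial in the horizon, and the published linear-programming methods take at least quadratic time even on sparse instances. We show that neither cost is necessary. For every fixed $\eta>0$, an MDP of input size $m$ and horizon $H$ can be solved in $m^{1+\eta}\,\mathrm{polylog}(mH/\varepsilon)$ arithmetic operations. The time is $m^{1+o(1)}$ whenever $\log(H/\varepsilon)=m^{o(1)}$. The same holds for multichain average-reward MDPs, with the bias span and the gain-dropping time entering only through their logarithms. The main ingredient is a structure theorem for arbitrary Markov chains: all Green's functions are well-conditioned combinations of a family of local ones with subpolynomial overlap.

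## 1 Introduction

Planning in a known MDP is the basic computational problem of dynamic programming. Its input is a list of transition probabilities and rewards, and one would like to solve it in roughly the time needed to read that list.

Value iteration (VI) reads the list once per iteration, and its iteration count grows with the time over which decisions have consequences. The problem is most severe in multichain average-reward MDPs, where a policy must also reach the best recurrent class. Zurek and Chen [ZC25] measure the difficulty of this task by the *gain-dropping time* and obtain error $O(1/k)$ after $k$ iterations. Lower bounds for VI-type methods [LR25] show that polynomial rates are inherent to that class of algorithms.

Evaluating a *fixed* policy has no such cost: it takes nearly linear time, with polylogarithmic dependence on the horizon and the accuracy [CKK+18, AJSS19]. In this paper we prove that optimizing over all policies is almost as cheap as evaluating one.

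### 1.1 Problem setup

**MDPs.** Let $\mathcal S$ be the states and $\mathcal A$ the state-action pairs, which we call actions. Action $a$ is available at state $s(a)$, has reward $r_a\in[-1,1]$, and has a substochastic transition row $P_a$. The missing mass is the probability of termination. Every state has an action, and the input size is $m=|\mathcal A|+\mathrm{nnz}(P)$.

The MDP has *horizon at most $H$* if every stationary policy terminates within $H$ steps in expectation from every state. Then $V^\pi=(I-P_\pi)^{-1}r_\pi$ and $V^\star=\max_\pi V^\pi$. This covers stochastic shortest path problems with proper policies. It also covers $\gamma$-discounted MDPs, by using $\gamma P$ and $H=1/(1-\gamma)$.

**Average reward.** Here $P$ is stochastic and $r\in[0,1]^{\mathcal A}$, with no connectivity assumption. We write $\rho^\pi,\rho^\star$ for the gain and optimal gain, $h^{\pi^\star}$ for the bias of a Blackwell-optimal policy, and $\mathcal T_\gamma$ for the discounted Bellman operator. The gain-dropping time $\mathsf T_{\rm drop}$ is the largest expected number of uses of actions with $P_a\rho^\star<\rho^\star(s(a))$, over all policies and initial states. Following [ZC25], put
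$$M=\min\big\{\|h\|_{\rm sp},\ \|h^{\pi^\star}\|_{\rm sp}+\mathsf T_{\rm drop}+\|h^{\pi^\star}\|_{\rm sp}\mathsf T_{\rm drop}\big\},$$
where $h$ solves both the modified and the unmodified multichain Bellman equations.

**Conventions.** Time counts real arithmetic operations, comparisons, elementary functions and uniform random draws. Given an accuracy $\varepsilon\in(0,1)$ and a failure probability $p\in(0,1)$, set
$$\Lambda=\log\frac{16mH}{\varepsilon p}.$$
The symbol $\alpha$ denotes a known bound of the form
$$\alpha=\exp\Big(O\big(\sqrt{\log(m\Lambda)\log\Lambda}\big)\Big),$$
and may change between occurrences. Thus $\alpha$ absorbs $\mathrm{poly}(\Lambda)$ and fixed powers of itself. A quantity is *negligible* if it is at most $e^{-c\Lambda}$, for a constant $c$ that we may take as large as we wish. Every randomized construction below fails with negligible probability.

**Linear systems.** We use one algorithm from the literature.

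**Fact 1.1** ([AJSS19, Theorem 2], with the solver of [CKK+18]). *Let $K$ be an $n\times n$ substochastic matrix with $n=O(m)$ and $\|(I-K)^{-1}\|_{\infty\to\infty}\le e^{O(\Lambda)}$. A linear system in $I-K$ or its transpose can be solved with negligible relative error in time $(n+\mathrm{nnz}(K))\,\mathrm{poly}(\Lambda)$.*

The failure probability is made negligible by checking the residual and repeating.

### 1.2 Prior work and their limitations

For multichain MDPs, our point of comparison is the following result.

**Proposition 1.2** ([ZC25, Lemma 4.1 and Theorem 4.5]). *If $\gamma\ge1/2$, $V\ge0$, and $\pi$ is deterministic and greedy for $r+\gamma PV$, then*
$$\|\rho^\pi-\rho^\star\|_\infty\le(\mathsf T_{\rm drop}+1)\big[(1-\gamma)(4+7M)+16\|\mathcal T_\gamma V-V\|_\infty\big].$$
*For $k\ge2$, there is an algorithm that uses $2k$ Bellman iterations and has error at most $(\mathsf T_{\rm drop}+1)(71M+2)/(k-1)$.*

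That algorithm takes time $\Theta(mk)$. For discounted MDPs, the main published bounds are as follows, omitting polylogarithmic factors.

| Method | Time |
|---|---|
| Value iteration | $mH$ |
| Variance-reduced VI [JKSW24] | $m+\lvert\mathcal A\rvert H^2$ |
| General linear programming [CLS19] | about one $\lvert\mathcal A\rvert\times\lvert\mathcal A\rvert$ matrix product |
| Interior point method [BLL+21] | $\lvert\mathcal A\rvert\lvert\mathcal S\rvert+\lvert\mathcal S\rvert^{2.5}$ |
| Deterministic transitions only [JKLS25] | $m+\lvert\mathcal S\rvert^{1.5}$ |
| **This paper** | $m^{1+\eta}$ for every $\eta>0$ |

The first two bounds, and the trade-off between them in [JKSW25], are polynomial in $H$. The next two are at least quadratic in $m$ when there are boundedly many transitions per state. The fifth relies on having two variables per constraint, which fails once an action has two successors. Appendix B discusses further work.

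### 1.3 Our contributions

Theorem 5.2 solves every MDP of horizon $H$ in time
$$m\cdot\exp\Big(O\big(\log^{3/4}(m\Lambda)\,\log^{1/4}\Lambda\big)\Big).\tag{1}$$
By Young's inequality, this is at most $m^{1+\eta}\Lambda^{O(\eta^{-3})}$ for every $\eta\in(0,1)$. The exponent of $m$ is optimal, since the input must be read. Corollary 5.3 attains the multichain error bound of Proposition 1.2 in time $m^{1+\eta}\mathrm{polylog}(mk)$ instead of $mk$.

The proof has four steps.

1. Theorem 2.2 gives a sparse dictionary for the Green's functions of any Markov chain.
2. Theorem 3.3 uses it to describe the feasible directions of the MDP linear program by sparse systems whose solutions have small $\ell_1$ norm.
3. Theorem 4.1 solves such systems in time almost linear in that norm.
4. Lemma 5.1 shows that one such solve halves the duality gap.

## 2 Multiscale structure of Markov chains

Let $K$ be a substochastic matrix on a set $V$, with $|V|+\mathrm{nnz}(K)=O(m)$. Assume that its walk $(X_t)$ has expected lifetime $e^{O(\Lambda)}$ from every start. We assume neither reversibility nor mixing. A terminated walk belongs to no subset of $V$.

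For $z\in Q\subseteq V$, the *Green's function* $g_z^Q(v)$ is the expected number of visits to $v$, starting from $z$, before the walk leaves $Q$. Set $g_z^Q=0$ for $z\notin Q$, and $g_\nu^Q=\sum_z\nu(z)g_z^Q$. We omit the superscript when $Q=V$.

Let $T_j$ be independent of the walk, with $\Pr(T_j=t)=2^{-j}(1-2^{-j})^t$ for $t\ge0$. The law of $X_{T_j}$ is given by the kernel
$$R_j=2^{-j}\big(I-(1-2^{-j})K\big)^{-1}.$$
A *hierarchy* is a sequence of partitions of $V$ at levels $0,\dots,L$, each refining the next, running from the singletons to $\{V\}$. Its members are *cells*. The same set at two levels counts as two cells.

**Lemma 2.1.** *In time $(|V|+\mathrm{nnz}(K))\,\mathrm{poly}(\Lambda)$ one can construct $O(\Lambda)$ hierarchies, with $3\le L=O(\Lambda)$, that have the following properties.*

*(a) If $v,v'$ share a level-$j$ cell, then $\|R_j(v,\cdot)-R_j(v',\cdot)\|_1\le1/(4L)$.*

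*(b) For $j<L$, each $v$ has a level-$j$ cell $C_j(v)\ni v$, in one of the hierarchies, such that the following holds. Cut the walk into segments, ending a segment that starts at $v$ when it leaves $C_j(v)$. From any start, the expected number of segments begun by time $t$ is at most $\mathrm{poly}(\Lambda)(1+t2^{-j})$.*

*(c) In the first hierarchy, from any start, the expected number of level-$j$ cells visited by time $t$ is at most $\alpha(1+t2^{-j})$.*

So the walk crosses few cells in the time it takes to forget its position within a cell. We apply the lemma recursively, with $J=\lceil\exp\sqrt{\log(m\Lambda)\log\Lambda}\rceil$.

**Algorithm 1: Dictionary$(Q)$**

1. Declare $Q$ a *piece*. If $|Q|\le J$, output the *atoms* $g_z^Q$ for $z\in Q$, and return.
2. Apply Lemma 2.1 to the restriction of $K$ to $Q$. Call a cell *large* if it has more than $|Q|/J$ points, and *small* otherwise.
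3. For each large cell, of level $j$ say, choose a point $c$ in it. Output the atom $g_\nu^Q$ with $\nu=R_j(c,\cdot)$, where $R_j$ refers to the restricted chain.
4. Call Dictionary$(C)$ for every small cell $C$.

**Theorem 2.2.** *Dictionary$(V)$ runs in time $\alpha m$. Its pieces form at most $\alpha$ families of pairwise disjoint sets, and each piece has at most $\alpha$ atoms. Every $g_z$ is a linear combination of atoms whose coefficients have $\ell_1$ norm at most $\alpha$.*

Atoms are computed with negligible error and with support in their piece. The last assertion holds exactly for these computed atoms.

Pieces from different families may cross each other arbitrarily. The next lemma fits all of them to one hierarchy.

**Lemma 2.3.** *In time $\alpha m$ one can construct one hierarchy and, for each piece $Q$, a collection $\mathcal C_Q$ of disjoint cells covering $Q$, with two properties. Each cell belongs to at most $\alpha$ collections. From any start in $Q$, the walk visits at most $\alpha$ members of $\mathcal C_Q$ in expectation before leaving $Q$.*

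## 3 Sparse descriptions of the MDP linear program

Assume from now on that every action has at most two successors. Appendix F gives the reduction to this case. Define $(Dv)_a=v(s(a))-P_av$. For $b>0$, the MDP corresponds to the dual pair
$$\max\{r^\top\mu: D^\top\mu=b,\ \mu\ge0\},\qquad\min\{b^\top v: Dv\ge r\}.\tag{2}$$
Call $\mu$ *admissible* if $\mu>0$ and $D^\top\mu\in[1/2,2]^{\mathcal S}$. Such a $\mu$ is the occupancy measure of a stationary policy, so $\|\mu\|_1\le2|\mathcal S|H$.

Put $A=\mathrm{diag}(\mu)D$. After rescaling by $\mu$, the feasible directions of (2) are $\ker A^\top$ and $\mathrm{range}\,A$. Both have obvious sparse descriptions, but these can have condition number polynomial in $H$. We need better ones.

**Definition 3.1.** A *stable description* of a subspace $\Gamma$ is a homogeneous linear system $F(y,w)=0$ with auxiliary variables $w$. The matrix $F$ has at most $\alpha m$ rows and columns, at most $\alpha$ nonzeros in each row and column, and entries in $[-1,1]$. We require two properties.

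- *Mass.* Every $y\in\Gamma$ extends to a solution with $\|w\|_1\le\alpha\|y\|_1$.
- *Rounding.* If $\|F(y,w)\|_\infty\le\delta$, then some $y'\in\Gamma$ with $\|y'-y\|_\infty\le\alpha\delta$ can be computed in time $\alpha m$.

**Lemma 3.2.** *Let $\Gamma$ be spanned by given vectors on at most $\alpha m$ ordered coordinates. Suppose that each vector is supported in a given interval, and that each coordinate lies in at most $\alpha$ of these intervals, counted with multiplicity. Then stable descriptions of $\Gamma$ and $\Gamma^\perp$ can be computed in time $\alpha m$.*

**Theorem 3.3.** *For every admissible $\mu$, stable descriptions of $\mathrm{range}\,A$ and $\ker A^\top$ can be computed in time $\alpha m$. Rounding to $\mathrm{range}\,A$ also returns a preimage under $A$. Rounding to $\ker A^\top$ is carried out up to negligible error.*

We apply Section 2 to the time reversal of the policy defined by $\mu$. The image of an atom under $A$ can have large $\ell_1$ norm, so cancellation between atoms is essential. However, its entries are bounded by hitting probabilities, so Lemma 2.3 splits it into blocks with small total sup norm. Lemma 3.2 then handles the cancellation between blocks.

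## 4 Solving sparse systems of inequalities

**Theorem 4.1.** *Let $F$ have entries in $[-1,1]$ and at most $d\ge2$ nonzeros in each row and column. Suppose that $Fw\le q$ has a solution $w^\star$. Let $U$ be a known upper bound on $\|w^\star\|_1+\|q\|_1$ plus the number of rows and columns. For $\delta\in(0,1)$ and any integer $\ell\ge1$, one can deterministically find $w$ with $Fw\le q+\delta\mathbf 1$ in time*
$$(U/\delta)^{1+O(1/\ell)}\,(d\ell)^{O(\ell)}\log^{O(1)}(U/\delta).$$

The algorithm simulates continuous-time multiplicative weights for time $O(\log U/\delta)$. The total weight stays $O(U\log U)$, and a coordinate changes quickly only when a neighbor is heavy. We therefore update each coordinate at a rate set by the weight near it. Between updates we use a Taylor polynomial of order $\ell$, which depends only on a neighborhood of radius $\ell$.

## 5 Almost-linear-time planning

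Let $N=|\mathcal A|$. For an admissible $\mu$ and a vector $v$, put $\sigma=Dv-r$. Call $(\mu,v)$ *$(t,c)$-centered* if
$$\mu_a\sigma_a\ge t/c\quad\text{for all }a,\qquad\mu^\top\sigma\le cNt.$$
A $(t,2)$-centered pair is both $(t/2,4)$-centered and $(2t,4)$-centered.

**Lemma 5.1.** *For any rewards, a $(t,4)$-centered pair can be transformed in time (1) into a pair that satisfies the $(t,2)$-centering inequalities. The vector $D^\top\mu$ changes negligibly.*

We call this operation *recentering*.

**Algorithm 2: Long-step planning**

1. Compute the occupancy measure $\mu$ of the uniform policy for $b=\mathbf 1$. Set $v=0$ and $t=1$, and use the artificial rewards $r^0_a=-1/\mu_a$.
2. Until $t\ge24N^2H$, double $t$ and recenter.
3. Restore the true rewards and recenter.
4. Until $t\le\varepsilon/(4NH)$, halve $t$ and recenter.
5. Return $v$ and a policy $\hat\pi$ that minimizes $\sigma_a$ at each state.

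**Theorem 5.2.** *Given any MDP of size $m$ and a bound $H$ on its horizon, one can compute in time (1) a vector $v$ and a deterministic policy $\hat\pi$ such that, with probability at least $1-p$,*
$$V^{\hat\pi}\le V^\star\le v\le V^{\hat\pi}+\varepsilon\mathbf 1.$$

**Corollary 5.3.** *Fix $\eta>0$. Given any multichain average-reward MDP and an integer $k\ge2$, one can compute in time $m^{1+\eta}\,\mathrm{polylog}(mk/p)$ a deterministic policy such that, with probability at least $1-p$,*
$$\|\rho^{\hat\pi}-\rho^\star\|_\infty\le\frac{(\mathsf T_{\rm drop}+1)(7M+5)}{k}.$$

The algorithm needs only $k$ as a parameter. Error $\varepsilon$ is reached in time polylogarithmic in $\mathsf T_{\rm drop}$, $\|h^{\pi^\star}\|_{\rm sp}$ and $1/\varepsilon$. The lower bounds for VI do not apply, because our algorithm uses the entries of $P$ directly.

## 6 Conclusion and limitations

We have shown that planning in discounted, terminating and multichain average-reward MDPs takes almost-linear time. The algorithm is randomized and needs the transition probabilities explicitly. We count real arithmetic operations and have not analyzed bit complexity. The subpolynomial factor is too large for practical use, and the power of $\Lambda$ grows as $\eta\to0$. Whether time $m\,\mathrm{poly}(\Lambda)$ is achievable remains open.

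## References

- [AJSS19] A. Ahmadinejad, A. Jambulapati, A. Saberi, A. Sidford. Perron–Frobenius theory in nearly linear time. SODA 2019.
- [Alp93] B. Alpert. A class of bases in $L^2$ for the sparse representation of integral operators. SIAM J. Math. Anal., 1993.
- [Aro98] S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. J. ACM, 1998.
- [BLL+21] J. van den Brand et al. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. STOC 2021.
- [CJST20] Y. Carmon, Y. Jin, A. Sidford, K. Tian. Coordinate methods for matrix games. FOCS 2020.
- [CKK+18] M. Cohen et al. Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations. FOCS 2018.
- [CKL+22] L. Chen et al. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
- [CLS19] M. Cohen, Y. T. Lee, Z. Song. Solving linear programs in the current matrix multiplication time. STOC 2019.
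- [CM06] R. Coifman, M. Maggioni. Diffusion wavelets. Appl. Comput. Harmon. Anal., 2006.
- [Flow26] Maximum flow and minimum-cost flow in near-linear time. arXiv:2612.21496.
- [GK95] M. Grigoriadis, L. Khachiyan. A sublinear-time randomized approximation algorithm for matrix games. Oper. Res. Lett., 1995.
- [GST26] A. Graur, A. Sidford, T.-W. Tu. Randomization for faster exact optimization of discounted Markov decision processes. arXiv:2606.05110.
- [GW84] C. Gear, D. Wells. Multirate linear multistep methods. BIT, 1984.
- [HS98] J. Hofbauer, K. Sigmund. *Evolutionary Games and Population Dynamics*. Cambridge, 1998.
- [Ind06] P. Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. J. ACM, 2006.
- [JKLS25] S. Jiang, M. Kapralov, L. Li, A. Sidford. Generalized flow in nearly-linear time on moderately dense graphs. arXiv:2510.17740.
- [JKSW24] Y. Jin, I. Karmarkar, A. Sidford, J. Wang. Truncated variance reduced value iteration. NeurIPS 2024.
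- [JKSW25] Y. Jin, I. Karmarkar, A. Sidford, J. Wang. Reusing samples in variance reduction. arXiv:2509.02526.
- [LR25] J. Lee, E. Ryu. Optimal non-asymptotic rates of value iteration for average-reward Markov decision processes. ICLR 2025.
- [Owh17] H. Owhadi. Multigrid with rough coefficients and multiresolution operator decomposition from hierarchical information games. SIAM Review, 2017.
- [SG26] Approximating the values of concurrent stochastic games in polynomial time. arXiv:2612.28612.
- [She13] J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
- [Wri97] S. Wright. *Primal-Dual Interior-Point Methods*. SIAM, 1997.
- [ZC25] M. Zurek, Y. Chen. Faster fixed-point methods for multichain MDPs. arXiv:2506.20910.

## A Guide to appendices

Appendix B discusses related work and the origins of our tools. Appendices C, D, E and F prove the results of Sections 2, 3, 4 and 5, respectively.

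## B Related work

**Flows and exact algorithms.** Minimum-cost flow can be solved in almost-linear time [CKL+22], and a near-linear bound has been announced [Flow26]. In an MDP, each action splits its flow among its successors in prescribed proportions, which those problems do not allow. A separate line of work seeks exact solutions. It includes reductions from exact to approximate MDP solving [GST26] and a strongly polynomial algorithm for linear programming announced by OpenAI (see [SG26]).

**Multiscale bases.** Well-conditioned changes of variables are central to congestion approximators [She13]. Multiscale bases built from a diffusion or an elliptic operator include diffusion wavelets [CM06] and gamblets [Owh17]. Theorem 2.2 is in this spirit, but gives $\ell_1$ and overlap bounds for every chain. Lemma 2.1 uses Cauchy sketches [Ind06] and randomly shifted grids [Aro98]. Lemma 3.2 adapts the multiwavelet construction of [Alp93].

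**Dynamics and path following.** The Lyapunov function in Appendix E is the classical one for Lotka–Volterra systems [HS98]. Updating coordinates in proportion to their weight appears in [GK95, CJST20], and local time steps are standard in numerical integration [GW84]. Our centering condition is a version of the wide neighborhood of interior point theory [Wri97].

## C Proofs for the multiscale structure

**Proof of Lemma 2.1.** Choose $L\ge3$ with $L=O(\Lambda)$ so that every row of $R_L$ has mass at most $1/(8L)$. This is possible by the lifetime bound, and it gives (a) at level $L$. Property (c) is trivial at level $L$, and all three properties are trivial at level $0$.

*Coordinates.* For each $1\le j<L$, draw $O(\Lambda)$ vectors $\xi\in\mathbb R^V$ with independent standard Cauchy entries. From the positive and negative parts of each, form the two functions $f=\mathbf 1+R_j\xi^{\pm}$. We call $\kappa\log f$ a *coordinate of scale $j$*, where $\kappa$ is a large constant times $\Lambda L$. There are $k=O(\Lambda^2)$ coordinates. Except with negligible probability, $1\le f\le e^{O(\Lambda)}$ for all of them. We compute them with negligible error using Fact 1.1.

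Let $\nu,\nu'$ be the rows of $R_j$ at $v,v'$, and suppose $\|\nu-\nu'\|_1>1/(4L)$. The variable $\langle\nu-\nu',\xi\rangle$ is Cauchy with scale $\|\nu-\nu'\|_1$, so its absolute value exceeds $1/(4L)$ with probability at least $1/2$. Truncating $\xi$ at $100|V|$ and applying Markov's inequality gives $\langle\nu+\nu',|\xi|\rangle=O(\Lambda)$ with probability at least $3/4$.

When both events occur, one of the two functions has $|f(v)-f(v')|\ge1/(8L)$ and $f(v),f(v')=O(\Lambda)$. Its coordinate then separates $v$ from $v'$ by more than $2$. By repetition and a union bound, every such pair is separated by some coordinate of scale $j$.

*Movement bound.* Fix $j\ge1$, $\delta\in(0,1)$ and stopping times $0=\tau_0<\tau_1<\cdots$. Call $[\tau_i,\tau_{i+1}]$ a *move* if the walk is alive at $\tau_{i+1}$ and some coordinate of scale at least $j$ differs by at least $\delta/2$ between the endpoints. We claim
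$$\mathbb E\,\#\{\text{moves completed by time }t\}\le\mathrm{poly}(\Lambda)\,\delta^{-2}(1+t2^{-j}).\tag{3}$$

Take a function $f$ of scale $j'\ge j$, set $f=1$ after termination, and put $\theta=1-2^{-j'}$. Since $R_{j'}=(1-\theta)I+\theta KR_{j'}$, the process $Y_n=\theta^nf(X_n)$ is a positive supermartingale. Let $Z_i=\log(Y_{\tau_{i+1}\wedge t}/Y_{\tau_i\wedge t})$. Optional stopping gives $\mathbb Ee^{Z_i}\le1$, and hence
$$\sum_i\mathbb E\big[e^{Z_i}-1-Z_i\big]\le\mathbb E\log(Y_0/Y_t)\le O(\Lambda)+2t2^{-j}.$$

Put $\delta'=\delta/(2\kappa)$. If $\log f$ changes by at least $\delta'$ over a segment, then either $|Z_i|\ge\delta'/2$ or the segment has length at least $2^j\delta'/4$. The first case contributes $\Omega(\delta'^2)$ to the sum above. The second occurs at most $4t2^{-j}/\delta'$ times. Summing over the coordinates proves (3).

*Hierarchies.* Add an independent uniform shift in $[0,1)$ to each computed coordinate. For $j\ge1$, put two points in the same level-$j$ cell if the integer parts of all their shifted coordinates of scale at least $j$ agree. This defines a hierarchy satisfying (a). Repeat with $O(\Lambda)$ independent sets of shifts.

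For (b), take $\delta=1/(4k)$. With probability at least $1/2$, all shifted coordinates of a given $v$ are at distance at least $\delta$ from the integers. So every $v$ has a hierarchy in which this holds, and we let $C_j(v)$ be its cell there. A segment that leaves $C_j(v)$ alive is a move, so (3) applies.

For (c), take $n=\lceil\sqrt{\log_2(2|V|)}\rceil$ and $\delta=2^{-n}/(2k)$. A given point has $n$ or more shifted coordinates within $\delta$ of an integer with probability at most $(2k\delta)^n\le1/(2|V|)$. So, except with negligible probability, some hierarchy has no such point. We find it by inspection and list it first.

End a segment when a computed coordinate of scale at least $j$ has changed by at least $\delta$. Before it ends, a segment meets at most $2^n$ level-$j$ cells. By (3), the expected number of cells visited is at most $8^n\,\mathrm{poly}(\Lambda)(1+t2^{-j})$. ∎

**Proof of Theorem 2.2.** The recursion has depth $O(1+\log m/\log J)$. Index the families by the sequence of (hierarchy, level) choices made in the recursion. Pieces with the same index are disjoint, and there are $\Lambda^{O(1+\log m/\log J)}\le\alpha$ indices. Each partition has at most $J$ large cells, so each piece has at most $J\,\mathrm{poly}(\Lambda)\le\alpha$ atoms. The time bound follows from Lemma 2.1 and Fact 1.1.

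For the coefficient bound, it suffices to show that one level of recursion loses a factor $\mathrm{poly}(\Lambda)$. Consider a piece with more than $J$ points, and rename it $V$. Let $\|u\|_\star$ be the least $\ell_1$ norm of the coefficients in a representation of $u$ by

- the atoms output in step 3 for this piece, and
- the functions $g_v^C$ with $C$ a small cell.

This is a norm on $\mathbb R^V$, because singletons are small. We show that $\beta=\max_z\|g_z\|_\star$ is at most $\mathrm{poly}(\Lambda)$.

Let $j(v)\in\{1,\dots,L\}$ be the least level at which $v$ lies in a large cell of some hierarchy. Then $v$ lies in a large cell at every higher level too. By Lemma 2.1(a), for $j\ge j(v)$ the row $R_j(v,\cdot)$ is within $1/(4L)$ in $\ell_1$ of the source $\nu$ of an atom. Therefore
$$\|g_{R_j(v,\cdot)}\|_\star\le1+\beta/(4L)\qquad\text{for }j\ge j(v).\tag{4}$$

Fix $z$ and put $j=j(z)$. Cut the walk from $z$ into the segments of Lemma 2.1(b) at level $j-1$. Let $\tau$ be the first time at which a segment begins at a point $v$ with $j(v)<j$, with $\tau=\infty$ if there is none. Every segment begun before $\tau$ runs in a small cell. Define
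$$\nu(v)=\Pr(\tau\le T_j,\ X_\tau=v),\qquad\nu'(v)=\Pr(T_j<\tau,\ X_{T_j}=v).$$
Since $T_j$ is memoryless, $R_j(z,\cdot)=\nu'+\nu R_j$. Let $o$ be the expected occupation measure of the walk before time $\tau\wedge T_j$. The strong Markov property gives
$$g_z=o+g_\nu+g_{\nu'}=o+g_\nu+g_{R_j(z,\cdot)}-g_{\nu R_j}.\tag{5}$$

Consider a segment that starts at $v$ in the cell $C$ and stops at $X_{\rm end}$, either on leaving $C$ or at time $T_j$. Its conditional expected occupation measure is $g_v^C-\mathbb E\,g^C_{X_{\rm end}}$, which has norm at most $2$. Since $\mathbb ET_j<2^j$, Lemma 2.1(b) gives $\|o\|_\star\le\mathrm{poly}(\Lambda)$.

Let $\beta_j=\max\{\|g_v\|_\star:j(v)\le j\}$, with the empty maximum equal to $0$. The measure $\nu$ has mass at most $1$ and is supported on points with $j(v)<j$. So (4) and (5) give
$$\beta_j\le\beta_{j-1}+\mathrm{poly}(\Lambda)+\beta/(2L).$$
Summing over $j$ gives $\beta\le\mathrm{poly}(\Lambda)+\beta/2$, as required.

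Finally, replace the atoms by their computed approximations. The representation of $g_z$ then has a negligible residual $e$. We can write $e=g_\nu$ with $\nu=e(I-K)$ and $\|\nu\|_1\le1/2$. Representing the residual in the same way, and summing the resulting geometric series, gives an exact representation with at most twice the coefficient bound. ∎

**Proof of Lemma 2.3.** Use the first hierarchy of Lemma 2.1 for the whole chain, and choose a representative $c$ in each cell.

For each family, label its pieces with distinct strings of $O(\log m)$ bits. For each level $j$ and each bit position, apply $R_j$ to the indicator of the union of the pieces having a $1$ in that position. Evaluating at $c$ and rounding at $1/2$ gives a string for each level-$j$ cell. The cell *selects* the piece with that label, if there is one. This takes time $\alpha m$.

A cell selects at most one piece per family, and it selects $Q$ whenever $R_j(c,Q)\ge0.6$. In particular, every singleton in $Q$ selects $Q$. Let $\mathcal C_Q$ consist of the cells that select $Q$ and have no ancestor that does. These cells are disjoint and cover $Q$, and each cell lies in at most $\alpha$ collections.

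Fix $j<L$. Let $n_j$ be the maximum, over starts in $Q$, of the expected number of level-$j$ members of $\mathcal C_Q$ visited before leaving $Q$. Suppose the walk reaches such a member at a point $v$. Its parent did not select $Q$, so Lemma 2.1(a) gives
$$R_{j+1}(v,Q)\le0.6+1/(4L)\le0.7.$$
Run the walk for a further $T_{j+1}$ steps. By Lemma 2.1(c), it visits at most $\alpha$ level-$j$ cells in expectation. With probability at least $0.3$ it has left $Q$ by then. Hence $n_j\le\alpha+0.7n_j$. Sum over $j$, noting that level $L$ has only one cell. ∎

## D Proofs for the sparse descriptions

**Proof of Lemma 3.2.** Call the given vectors *generators*, and build a balanced binary tree of intervals on the coordinates. For a node $I$, define:

- $\Gamma_I$, the span of the generators whose intervals are contained in $I$;
- $V_I$, the span of the restrictions to $I$ of all generators;
- $U_I=V_I\ominus\Gamma_I$, the orthogonal complement of $\Gamma_I$ in $V_I$.

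Say that a generator *crosses* $I$ if its interval meets $I$ but is not contained in $I$. Such an interval contains an endpoint of $I$, so $\dim U_I\le\alpha$. At the root, $U_I=0$.

If $I$ has children $I',I''$, then
$$\Gamma_{I'}\oplus\Gamma_{I''}\subseteq\Gamma_I\subseteq V_I\subseteq V_{I'}\oplus V_{I''}.$$
The three successive orthogonal complements in this chain give a decomposition
$$Z_I:=U_{I'}\oplus U_{I''}=G_I\oplus U_I\oplus G'_I.$$
At a leaf, use the chain $0\subseteq\Gamma_I\subseteq V_I\subseteq\mathbb R^I$ and $Z_I=\mathbb R^I$. In both cases $G_I\subseteq\Gamma$ and $G'_I\subseteq\Gamma^\perp$.

Orthonormal bases of these spaces can be computed bottom-up. At each node, store the projection onto $U_I$ of each crossing generator. At an internal node, the sums of the vectors stored at its children span $G_I\oplus U_I$. Those sums that come from generators contained in $I$ span $G_I$. Gram–Schmidt therefore costs $\alpha|I|$ per node, and $\alpha m$ in total.

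To describe $\Gamma$, introduce variables $u_I\in U_I$ and $h_I\in G_I$. Impose
$$u_{I'}+u_{I''}=u_I+h_I\quad\text{at internal nodes},\qquad y|_I=u_I+h_I\quad\text{at leaves}.\tag{6}$$
Write the variables and equations in orthonormal coordinates. The coefficients are then inner products of unit vectors, and the size and sparsity bounds hold.

For the mass property, let $y\in\Gamma$, and let $u_I,h_I$ be its orthogonal projections onto $U_I,G_I$. Its projection onto $G'_I$ vanishes, so (6) holds. The coordinate vectors of $u_I$ and $h_I$ have $\ell_1$ norm at most $\alpha\|y|_I\|_2\le\alpha\|y|_I\|_1$. Sum over the $O(\log(\alpha m))$ levels of the tree.

For rounding, suppose (6) holds with residuals $e_I\in Z_I$ whose coordinates are at most $\delta$ in absolute value. Adding all the equations gives $y=\sum_Ih_I+\sum_Ie_I$. Each $e_I$ is supported on $I$ and has Euclidean norm at most $\alpha\delta$. So $y'=\sum_Ih_I\in\Gamma$ satisfies $\|y'-y\|_\infty\le\alpha\delta$.

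For $\Gamma^\perp$, exchange the roles of $G_I$ and $G'_I$. ∎

**Proof of Theorem 3.3.** Let $S$ be the matrix that sums over the actions of each state. Put $\bar\mu=S\mu$, $b=D^\top\mu$ and $\mathcal L=SA$. Let $\pi$ be the policy that chooses $a$ with probability $\mu_a/\bar\mu(s(a))$. Define the reversed chain on $\mathcal S$ by
$$K(v,s)=\frac1{\bar\mu(v)}\sum_{a:\,s(a)=s}\mu_aP_{av}.$$
Row $v$ sums to $1-b(v)/\bar\mu(v)\le1-1/(4|\mathcal S|H)$, so Section 2 applies. Also
$$\mathcal L=(I-K)^\top\mathrm{diag}(\bar\mu),\qquad\mathcal L^{-1}e_z=g_z/\bar\mu,$$
with entrywise division.

Let $\Phi$ have as columns the computed atoms of Theorem 2.2, divided by $\bar\mu$. Put $B=A\Phi$. Then
$$\text{for each }z\text{ there is }w^z\text{ with }\mathcal L^{-1}e_z=\Phi w^z\text{ and }\|w^z\|_1\le\alpha.\tag{7}$$

*Entries of a column.* Let $z\in Q$ and $u=g_z^Q/\bar\mu$. Then $\mathcal Lu$ equals $e_z$ minus the exit distribution of the walk from $Q$. If $s\notin Q$, then $u(s)=0$, so $(Au)_a\le0$ for all actions at $s$. These entries sum to minus the probability of exiting at $s$. Consequently
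$$\sum_{a:\,s(a)\notin Q}|(Au)_a|\le1.\tag{8}$$

Now let $s\in Q$, and let $\omega$ be the probability that the walk from $z$ visits $s$ before leaving $Q$. We have
$$g_z^Q=g_z^{Q\setminus\{s\}}+\omega g_s^Q.$$
By the previous paragraph, the first term contributes a number in $[-\omega,0]$ to each $(Au)_a$ with $s(a)=s$.

For the second term, put $u'=g_s^Q/\bar\mu$. It is nonnegative, vanishes outside $Q$, and satisfies $u'=P_\pi u'$ on $Q\setminus\{s\}$. By the maximum principle, $u'\le u'(s)$. So the entries $(Au')_a$ at $s$ are nonnegative, and they sum to $(\mathcal Lu')(s)=1$. Hence
$$|(Au)_a|\le\Pr\nolimits_z\big(\text{the walk visits }s(a)\text{ before leaving }Q\big)\qquad\text{if }s(a)\in Q.\tag{9}$$
Averaging over $z$ extends (8) and (9) to every atom $g_\nu^Q$.

*Splitting the columns.* Order the actions so that, for each cell of Lemma 2.3, the actions of its states are consecutive. Split a column of $B$ with piece $Q$ into two kinds of blocks.

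- For each $C\in\mathcal C_Q$, take the entries with $s(a)\in C\cap Q$. Assign this block the interval of actions of $C$.
- Each nonzero entry with $s(a)\notin Q$ is a block with a one-point interval. Such an action has a successor in $Q$.

Each action has at most two successors, and its state lies in $L+1$ cells. So each action lies in at most $\alpha$ of all these intervals. By (8), (9) and Lemma 2.3, the sup norms of the blocks of any one column sum to at most $\alpha$. The errors in the computed atoms add a negligible amount.

Let the columns of $\hat B$ be the nonzero blocks, scaled to have sup norm $1$. Let $E$ copy the coefficient of each atom to its blocks and multiply by their sup norms. Then
$$B=\hat BE,\qquad\|\hat B\|_{\infty\to\infty}\le\alpha,\qquad\|E\|_{1\to1}\le\alpha.\tag{10}$$

Lemma 3.2 applies to $\Gamma_1=\{(w,Ew)\}$, whose natural generators have disjoint supports. It also applies to $\Gamma_2=\{(c,\hat Bc)\}$, after placing each coordinate of $c$ next to an action in the interval of its block. Their complements are
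$$\Gamma_1^\perp=\{(-E^\top c,c)\},\qquad\Gamma_2^\perp=\{(-\hat B^\top x,x)\}.$$

*The range.* Combine the stable descriptions of the conditions $(w,c)\in\Gamma_1$ and $(c,y)\in\Gamma_2$.

If $y\in\mathrm{range}\,A$, then $y=A\mathcal L^{-1}Sy$. By (7), $y=Bw$ for some $w$ with $\|w\|_1\le\alpha\|y\|_1$. Taking $c=Ew$ proves the mass property.

Given a $\delta$-approximate solution, round to $(w',Ew')$ and $(c',\hat Bc')$. Then $\|c'-Ew'\|_\infty\le\alpha\delta$ and $\|y-\hat Bc'\|_\infty\le\alpha\delta$. By (10), $\|y-A\Phi w'\|_\infty\le\alpha\delta$, and $\Phi w'$ is the required preimage.

*The kernel.* Combine the stable descriptions of the conditions $(c,x)\in\Gamma_2^\perp$ and $(0,c)\in\Gamma_1^\perp$.

If $A^\top x=0$, take $c=-\hat B^\top x$. Then $E^\top c=-\Phi^\top A^\top x=0$ and $\|c\|_1\le\alpha\|x\|_1$, which proves the mass property.

Given a $\delta$-approximate solution, rounding yields $x'$ and $c'$ for which
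$$\|x'-x\|_\infty,\quad\|\hat B^\top x'+c'\|_\infty,\quad\|E^\top c'\|_\infty$$
are all at most $\alpha\delta$. By (10), $\|B^\top x'\|_\infty\le\alpha\delta$. Let $\phi=\mathcal L^{-\top}A^\top x'$. By (7),
$$|\phi(z)|=|x'^\top Bw^z|\le\alpha\delta.$$
So $x'-S^\top\phi$ is within $\alpha\delta$ of $x$. It lies in $\ker A^\top$, because $A^\top S^\top=\mathcal L^\top$. Fact 1.1 computes $\phi$ with negligible error. ∎

## E Proof of Theorem 4.1

Splitting $w$ into positive and negative parts at most doubles $d$ and $U$, so assume $w^\star\ge0$. Write $x=(\lambda,w)$, with one multiplier $\lambda_i$ per row of $F$, and put
$$\Omega=\begin{pmatrix}0&F\\-F^\top&0\end{pmatrix},\qquad h=(-q,0),\qquad x^\star=(0,w^\star).$$
For $x\ge0$, skew-symmetry gives
$$(x-x^\star)^\top(\Omega x+h)=\lambda^\top(Fw^\star-q)\le0.\tag{11}$$
We simulate $\dot x_i=x_i(\Omega x+h)_i$ from $x(0)=\mathbf 1$.

**Local expansions.** Represent each nonzero $h_i$ by an extra neighbor of $i$ with constant value $|h_i|$ and coefficient $\pm1$. The system is then homogeneous and quadratic. Increase $d$ by one, so that it bounds the degree of the interaction graph.

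Let $\Psi_{i,k}(x)$ be the polynomial giving the $k$th time derivative of $x_i$ along the differential equation. By induction, $\Psi_{i,k}$ is a sum of at most $k!\,d^k$ terms. Each term is $x_i$, times a coefficient in $[-1,1]$, times $k$ variables within distance $k$ of $i$.

**The algorithm.** Set
$$W=10U\log U,\qquad T=\frac{\log W}{\delta},\qquad\zeta=\frac1{W^2T},\qquad\vartheta=\frac{(\zeta/8)^{1/\ell}}{24d}.$$
We maintain piecewise polynomial functions $\hat x_i(t)$. From now on, $x(t)$ denotes the trajectory driven by them:
$$x_i(t)=\exp\int_0^t(\Omega\hat x(s)+h)_i\,ds.$$
The constant coordinates have $\hat x_i=x_i$.

To *refresh* $i$ at time $t_0$, store $\bar x_i=x_i(t_0)$. Until its next refresh, use
$$\hat x_i(t)=\sum_{k<\ell}\Psi_{i,k}(x(t_0))\frac{(t-t_0)^k}{k!}.$$
Refresh every coordinate at time $0$.

Every coordinate, including the constant ones, has a clock that advances at rate $\bar x_i$. When its clock reaches $\vartheta$, the coordinate *fires*: we reset its clock and refresh all coordinates within distance $\ell+1$ of it. At time $T$, output the $w$-part of $T^{-1}\int_0^T\hat x$.

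**Invariants.** We claim that throughout $[0,T]$,
$$|\hat x_i-x_i|\le\zeta x_i,\qquad\tfrac12\le x_i/\bar x_i\le2,\qquad\|x\|_1\le W,\tag{12}$$
where $\|x\|_1$ excludes the constant coordinates. While (12) holds, the clock rates are bounded, so there are finitely many firings. A refresh makes $\hat x_i=\bar x_i=x_i$. By continuity, it therefore suffices to show that if (12) holds up to time $t$, then it holds strictly at $t$.

Fix $i$, and let $t_0$ be its last refresh. No coordinate $j$ within distance $\ell+1$ of $i$ fired during $(t_0,t)$. For such $j$, (12) gives
$$\int_{t_0}^t\bar x_j\le\vartheta,\qquad\int_{t_0}^tx_j\le2\vartheta,\qquad\int_{t_0}^t|\hat x_j|\le4\vartheta.$$
So for $j$ within distance $\ell$ of $i$, the function $\log x_j$ varies by at most $4d\vartheta\le1/6$ on $[t_0,t]$. Taking $j=i$ proves the second invariant strictly.

Let $\rho$ be the maximum of $x_j(s)$ over these $j$ and $s\in[t_0,t]$. The same bounds give $\rho(t-t_0)\le3\vartheta$. Thus $\theta:=d\rho(t-t_0)$ satisfies $\theta\le1/8$ and $\theta^\ell\le\zeta/8$.

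For $k<\ell$, along the driven trajectory,
$$\Big|\frac d{ds}\Psi_{i,k}(x(s))-\Psi_{i,k+1}(x(s))\Big|\le\zeta\,(k+1)!\,(d\rho)^{k+1}x_i(s).$$
Indeed, the derivative consists of the terms of $\Psi_{i,k+1}$, with one factor $x_j$ in each replaced by $\hat x_j$.

Now consider $\psi(s)=\sum_{k<\ell}\Psi_{i,k}(x(s))(t-s)^k/k!$. It satisfies $\psi(t_0)=\hat x_i(t)$ and $\psi(t)=x_i(t)$. Its derivative telescopes to $\Psi_{i,\ell}(x(s))(t-s)^{\ell-1}/(\ell-1)!$ plus the errors just bounded. Integrating, and using $x_i(s)\le2x_i(t)$, gives
$$|x_i(t)-\hat x_i(t)|\le2x_i(t)\Big(\theta^\ell+\zeta\sum_{k\ge1}\theta^k\Big)\le2\Big(\frac18+\frac17\Big)\zeta x_i(t)<\zeta x_i(t).$$
This is the first invariant.

For the third, let $\mathcal E=\sum_i(x_i-x_i^\star\log x_i)$, summed over the nonconstant coordinates. By (11) and (12),
$$\dot{\mathcal E}=(x-x^\star)^\top(\Omega\hat x+h)\le(x-x^\star)^\top\Omega(\hat x-x)\le2\zeta W^2.$$
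Since $\mathcal E(0)\le U$, we obtain $\|x(t)\|_1\le U+2+U\log W<W$.

**Accuracy and time.** The output $w$ satisfies
$$(Fw-q)_i=\frac{\log\lambda_i(T)}T\le\frac{\log W}T=\delta.$$
By (12), there are at most $2(W+U)T/\vartheta$ firings. We keep the integrals of the $\hat x_i$ up to their last refresh, and a priority queue of firing times. A firing involves $d^{O(\ell)}$ coordinates and $(d\ell)^{O(\ell)}$ terms. Since $1/\vartheta=24d\,(8W^2T)^{1/\ell}$, the stated time bound follows. ∎

## F Proofs of the planning results

**Proof of Lemma 5.1.** Let $(\mu,v)$ be the given pair, and let $\circ$ denote the entrywise product. Put $A=\mathrm{diag}(\mu)D$ and $y^0=\mu\circ\sigma/t$. Then $y^0\ge1/4$ and $\|y^0\|_1\le4N$.

Represent a new pair $(\mu',v')$ by $x=\mu'/\mu$ and $y=\mu\circ\sigma'/t$, so that $\mu'_a\sigma'_a=t\,x_ay_a$. The affine constraints are
$$x-\mathbf 1\in\ker A^\top,\qquad y-y^0\in\mathrm{range}\,A.\tag{13}$$
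These two subspaces are orthogonal. So, under (13), $x^\top y$ equals the affine function
$$G(x,y)=x^\top y^0+\mathbf 1^\top y-\mathbf 1^\top y^0.$$
Consider (13) together with the inequalities
$$G(x,y)\le N,\qquad x_a+\lambda^2y_a\ge2\lambda,\qquad\lambda^2x_a+y_a\ge2\lambda,\tag{14}$$
for all $a$ and all $\lambda\in\{0,2^{-6},2^{-5},\dots,1\}$.

*A solution of small norm exists.* The linear programs (2), with $b=D^\top\mu$, are strictly feasible. Hence their central path exists [Wri97, Chapter 2]: there are $x^\star,y^\star>0$ satisfying (13) with $x_a^\star y_a^\star=1$ for all $a$. This pair satisfies (14) by the AM–GM inequality. Moreover,
$$x^{\star\top}y^0+\mathbf 1^\top y^\star=N+\mathbf 1^\top y^0\le5N,$$
so $\|x^\star\|_1\le20N$ and $\|y^\star\|_1\le5N$.

*Finding an approximate solution.* Use $x-\mathbf 1$ and $y-y^0$ as variables, and replace (13) by the descriptions of Theorem 3.3. To handle the dense inequality $G\le N$, add a scalar variable $\xi$ with the constraints
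$$(x-\mathbf 1,\ y-y^0,\ \xi)\perp(y^0/N,\ \mathbf 1/N,\ -1),\qquad\xi\le1-\mathbf 1^\top y^0/N.$$
Describe the orthogonality constraint using Lemma 3.2 with a single generator. That generator has $\ell_1$ norm at most $6$, so an approximate solution determines $G/N$ to within $\alpha\delta$.

Write each equation as two inequalities. The right-hand side of the resulting system has $\ell_1$ norm $O(N)$, and the mass property gives a solution of $\ell_1$ norm at most $\alpha m$. So Theorem 4.1 applies with $U\le\alpha m$, $d\le\alpha$ and a sufficiently small $\delta=1/\alpha$. With
$$\ell=\big\lceil(\log(m\Lambda)/\log\Lambda)^{1/4}\big\rceil,$$
its running time is (1).

Rounding gives $(x',y')$ that satisfies (13), has $G\le(1+1/64)N$, and satisfies the other inequalities of (14) up to $1/64$. Here we treat the rounding to the kernel as exact, and account for its error at the end.

*Restoring centrality.* The vectors $\bar x=x'+\mathbf 1/64$ and $\bar y=y'+\mathbf 1/64$ satisfy the coordinatewise inequalities of (14) exactly. In particular they are nonnegative. Set
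$$x''=\tfrac78x'+\tfrac18\mathbf 1,\qquad y''=\tfrac78y'+\tfrac18y^0.$$
This pair satisfies (13), and
$$x''\ge\tfrac78\bar x+\tfrac1{64}\mathbf 1,\qquad y''\ge\tfrac78\bar y+\tfrac1{64}\mathbf 1.$$

Fix $a$. The case $\lambda=1$ shows that $\max(\bar x_a,\bar y_a)\ge1$, and by symmetry we may assume $\bar y_a\ge1$. If $\bar y_a>64$, then $x''_ay''_a\ge7/8$. Otherwise, choose $\lambda$ from the list with $\lambda\bar y_a\in[1/2,1]$. Then
$$\bar x_a\bar y_a\ge\lambda\bar y_a(2-\lambda\bar y_a)\ge\tfrac34,$$
so $x''_ay''_a>0.57$. Finally,
$$x''^\top y''=G(x'',y'')\le\tfrac78\cdot\tfrac{65}{64}N+\tfrac18\cdot4N<1.4N.$$

Return $\mu\circ x''$ and $v+tu$, where $Au=y''-y^0$ is obtained from the rounding. The actual computation perturbs $x''$ negligibly. Since $x''\ge1/64$, the $(t,2)$-centering inequalities survive. Since $\|\mu\|_1\le2NH$, the vector $D^\top\mu$ changes negligibly. ∎

**Proof of Theorem 5.2.** First we reduce to two successors per action. If an action has more than two, keep one of them. Send the probability of the others to a new state, whose single action has reward $0$ and the conditional distribution on those successors. Repeat as needed. The size stays $O(m)$, the horizon is at most $mH$, and the values of the original states are unchanged. So $\Lambda$ changes by a constant factor. Let $H$ and $N$ now refer to the new MDP, and run Algorithm 2.

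In step 1, Fact 1.1 gives $D^\top\mu=\mathbf 1$ up to negligible error. Hence $\mu_a\ge1/(2N)$ and $|r_a^0|\le2N$. All products $\mu_a\sigma_a$ equal $1$, so the initial pair is $(1,2)$-centered.

There are $O(\Lambda)$ recentering steps, so $\mu$ stays admissible throughout. In steps 2 and 4, the pair is $(t,4)$-centered before each recentering. In step 3, changing the rewards changes each product by at most
$$2NH(2N+1)\le6N^2H\le t/4,$$
so the pair is again $(t,4)$-centered.

At the end, $\sigma>0$ implies $v\ge V^\star$. Also $\mu^\top\sigma\le2Nt$, and every state has total occupancy at least $1/2$. So every state has an action with $\sigma_a\le4Nt$. Therefore
$$v-V^{\hat\pi}=(I-P_{\hat\pi})^{-1}\sigma_{\hat\pi}\le4NHt\,\mathbf 1\le\varepsilon\mathbf 1.$$

The $O(\Lambda)$ recentering steps take total time (1). There are $e^{O(\Lambda)}$ calls to randomized subroutines, each failing with negligible probability. A union bound makes the total failure probability at most $p$. ∎

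**Proof of Corollary 5.3.** Put $\gamma=1-1/k$, and apply Theorem 5.2 to $\gamma P$ with $H=k$ and $\varepsilon=1/(16k)$. The output satisfies $0\le V_\gamma^\star\le v\le V_\gamma^\star+\varepsilon\mathbf 1$. By monotonicity, $\mathcal T_\gamma v$ also lies between $V_\gamma^\star$ and $V_\gamma^\star+\varepsilon\mathbf 1$. Hence $\|\mathcal T_\gamma v-v\|_\infty\le\varepsilon$.

Return a deterministic policy that is greedy for $r+\gamma Pv$. Proposition 1.2 bounds its error by $(\mathsf T_{\rm drop}+1)(4+7M+1)/k$. ∎
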